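\documentclass[11pt]{amsart}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}

\title[Hwang's theorem on the formal principle]{A short proof of Hwang's theorem on the formal principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hwang proved that a general member of an unobstructed family of compact submanifolds satisfies the formal principle, provided that the normal bundles are globally generated and their sections separate points. His proof rests on Morimoto's form of Cartan's equivalence method and on the Cartan--K\"ahler theorem. We give a short proof that uses neither. Commutators of flows and the Weierstrass preparation theorem reduce the problem to analytic equations without derivatives, to which Artin's approximation theorem applies. The separation hypothesis is not needed, and the exceptional set is an explicit analytic subset. It follows that the formal principle holds for the zero section of every globally generated vector bundle on a compact complex manifold.
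\end{abstract}

\maketitle

\section{Introduction}

The infinitesimal neighborhoods of a compact complex submanifold record its embedding to every finite order. The formal principle asks whether, taken together, they also determine an actual neighborhood. We use the formulation and the notation of \cite{Hw19}.

\begin{definition}\label{d.FP}
Let $A$ be a compact complex submanifold of a complex manifold $X$, with ideal sheaf $I$. We write $(A/X)_\ell$ for the subspace defined by $I^{\ell+1}$, $(A/X)_\infty$ for the formal neighborhood, and $(A/X)_\sO$ for the germ of $X$ along $A$. A {\em formal map} from $(A/X)_\infty$ to a complex manifold $Y$ is a compatible sequence of holomorphic maps $(A/X)_\ell \to Y$.

The embedding $A \subset X$ {\em satisfies the formal principle} if, for every formal isomorphism $\psi: (A/X)_\infty \to (\tilde A/\tilde X)_\infty$ onto the formal neighborhood of a compact submanifold of a complex manifold, and for every $\ell \geq 1$, some biholomorphism $\Psi: (A/X)_\sO \to (\tilde A/\tilde X)_\sO$ agrees with $\psi$ on $(A/X)_\ell$.
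\end{definition}

An example of Arnold \cite{Ar} shows that the principle can fail. Hirschowitz \cite{Hi} expected it to hold whenever $A$ moves freely enough in $X$. In the form given in \cite{Hw19}, his conjecture reads as follows.

\begin{conjecture}\label{c.Hi}
The formal principle holds for every unobstructed compact submanifold with globally generated normal bundle.
\end{conjecture}

Commichau and Grauert \cite{CG} and Hirschowitz \cite{Hi} showed that formal isomorphisms converge under suitable positivity assumptions. The conjecture is also known for trivial normal bundles (see \cite{Ks}), where formal isomorphisms may diverge. Hwang \cite{Hw19} treated the range between these cases, for general members of a family. The purpose of this paper is to give a short proof of his theorem, in the following stronger form.

\begin{theorem}\label{t.main}
Let $X$ be a complex manifold, and let $\sK \stackrel{\rho}{\leftarrow} \sU \stackrel{\mu}{\rightarrow} X$ be the universal family over a subset $\sK$ of the Douady space of $X$. Assume that
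\begin{itemize}
\item[(i)] $\sK$ is open, connected and smooth;
\item[(ii)] $\rho$ is smooth and has connected fibers; and
\item[(iii)] $\mu$ is a submersion.
\end{itemize}
Then the formal principle holds for all members of $\sK$ outside a nowhere-dense closed analytic subset $\sS \subset \sK$.
\end{theorem}

Theorem 1.5 of \cite{Hw19} has the further hypothesis (iv) that, for each member $A$, the subspaces $H^0(A, N_{A/X} \otimes {\bf m}_x)$, $x \in A$, are pairwise distinct. Its proof regards the subbundles
$$T^\rho := {\rm Ker}({\rm d}\rho), \qquad T^\mu := {\rm Ker}({\rm d}\mu)$$
of $T\sU$ as a geometric structure. Morimoto's theory \cite{Mo} prolongs and reduces this structure until it is involutive, and the Cartan--K\"ahler theorem gives a local equivalence. Hypothesis (iv) serves to extend this equivalence along $A$, and a finite determination result from \cite{Hi} controls the order of approximation. The exceptional set comes from the successive steps of Morimoto's algorithm. Later work \cite{Hw24, HH} obtains convergence under additional hypotheses, by means of Cartan connections and a generalized Tanaka prolongation. We know of no other proof of the full theorem.

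Our proof has three steps. Put $\varphi = \psi \circ \mu$, and work at a point of $\sU$ where the Lie brackets of $T^\rho$ and $T^\mu$ generate a regular foliation. Take coordinates $(t,z)$ in which the leaves are the level sets of $t$.
\begin{itemize}
\item[(1)] Along a fiber of $\mu$, the map $\varphi$ is constant. Along a fiber of $\rho$, it is a holomorphic function of a finite jet at one point, because the fiber is compact and connected.
\item[(2)] This property passes to compositions of flows along the fibers. Commutators of such flows parametrize the leaves by a {\em finite} map. The preparation theorem then gives $\varphi(t,z) = \Theta(t,z,\lambda(t))$, where $\Theta$ converges and only $\lambda$ is formal.
\item[(3)] The equations to be solved contain no derivatives in $t$. They therefore become analytic equations for $\lambda$, and Artin's theorem replaces $\lambda$ by a convergent series.
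\end{itemize}
Apart from Frobenius' theorem and elementary facts, we quote three classical results: the preparation theorem for finite maps, Artin's approximation theorem, and the existence of spaces of holomorphic maps. They are stated as Theorems \ref{t.W}, \ref{t.Artin} and \ref{t.Hom}. No result of \cite{Hw19}, \cite{Hi} or \cite{Mo} is used.

Removing (iv) settles Conjecture 1.4 of \cite{Hw19}, which was proved there for Fano manifolds and for bundles whose sections separate points.

\begin{theorem}\label{t.bundle}
If $W$ is a globally generated vector bundle on a compact complex manifold, then the formal principle holds for the zero section in the total space of $W$.
\end{theorem}

When there is no variable $t$, step (2) already gives convergence.

\begin{theorem}\label{t.conv}
In Theorem \ref{t.main}, suppose that local sections of $T^\rho$ and $T^\mu$, with their iterated brackets, span the tangent space of $\sU$ at some point. Then, for each member $A$ of $\sK \setminus \sS$, every formal map from $(A/X)_\infty$ to a complex manifold converges.
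\end{theorem}

For formal isomorphisms, Hong and Hwang \cite[Theorem 1.8]{HH} prove convergence at general members under two nondegeneracy conditions on the family. On the other hand, they need $\mu$ to be submersive only generically. Theorem \ref{t.conv} implies the conjecture on rational curves made in \cite{Hw24}; see Remark \ref{r.curves}.

Section 2 concerns only power series and vector fields, and it provides steps (2) and (3). Section 3 contains step (1) and the proofs of the theorems.

Several of the ideas are borrowed. Working with $T^\rho$ and $T^\mu$ at a general point of $\sU$ is Hwang's idea, and transferring a formal map to a Douady space goes back to \cite{Hi}. The plan of parametrizing a formal map by its jets along a transversal to the orbits, and then applying Artin's theorem, comes from the work of Baouendi, Rothschild and Zaitsev \cite{BRZ} on real submanifolds of $\C^N$. Our compositions of flows correspond to the Segre chains of CR geometry, which Merker \cite{Me} described in terms of flows. The commutators are those of the usual proof of the Chow--Rashevskii theorem \cite[Chapter 2]{Mon}. The two points we have not seen elsewhere are that compactness of the fibers can replace the nondegeneracy conditions in this plan, and that a finite map makes the descent from chains to the ambient space immediate.

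\section{Formal power series along the orbits of vector fields}

\subsection{}
Power series may be vector-valued. When we write $F(u, f(u))$ with $f$ formal and call $F$ {\em convergent}, we mean that $F$ is holomorphic near $(0, f(0))$. Such substitutions are well defined and obey the chain rule. We denote by $j^r f$ the list of all partial derivatives of $f$ of orders $0, \ldots, r$.

\begin{theorem}\label{t.W}
Let $e: (\C^n,0) \to (\C^n,0)$ be a holomorphic germ such that $0$ is isolated in $e^{-1}(0)$. Let $\beta_1, \ldots, \beta_k$ be polynomials representing a basis of the finite-dimensional local algebra $\C\{x\}/(e_1, \ldots, e_n)$.
\begin{itemize}
\item[(1)] Every convergent series has the form $\sum_i \beta_i \cdot (f_i \circ e)$ with $f_i$ convergent.
\item[(2)] If $\sum_i \beta_i \cdot (f_i \circ e) = 0$ with $f_i$ formal, then all $f_i$ are zero.
\end{itemize}
\end{theorem}

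Part (1) is the finiteness form of the Weierstrass preparation theorem \cite[Section I.1.2]{GLS}, which also holds for formal series. Part (2) is the fact that a finite extension of regular local rings is free \cite[Theorem 23.1]{Ma}, so that a minimal set of generators is a basis.

\begin{theorem}[{\cite[Theorem 1.2]{At}}]\label{t.Artin}
Let $G(t,s)$ be convergent, and let $\lambda(t)$ be a formal series with $\lambda(0)=0$ and $G(t,\lambda(t))=0$. For every $\ell$ there is a convergent $\lambda'(t)$ with $G(t,\lambda'(t))=0$ and $\lambda' \equiv \lambda$ modulo $(t)^{\ell+1}$.
\end{theorem}

\subsection{}
Fix a formal series $\varphi(u)$ in the variables $u \in \C^n$.

\begin{definition}\label{d.adm}
A {\em motion} is a holomorphic germ $(\C^p \times \C^n, 0) \to (\C^n,0)$, written $(\tau,u) \mapsto g_\tau(u)$, with $g_0 = {\rm id}$. It is {\em $\varphi$-admissible} if
\begin{equation}\label{e.adm}
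\varphi(g_\tau(u)) = F(\tau, u, j^r\varphi(u))
\end{equation}
as formal series in $(\tau,u)$, for some $r$ and some convergent $F$.
\end{definition}

\begin{lemma}\label{l.comp}
If $g_\tau$ and $h_\sigma$ are $\varphi$-admissible, so is the motion $g_\tau \circ h_\sigma$ with parameters $(\tau,\sigma)$. Admissibility is also preserved by holomorphic substitutions $\tau = \kappa(\tau')$ with $\kappa(0)=0$.
\end{lemma}

\begin{proof}
The second assertion is clear. For the first, we claim that there are an integer $k$ and convergent series $F_i$ with
$$(j^i\varphi)(h_\sigma(u)) = F_i(\sigma, u, j^{k+i}\varphi(u)) \quad \mbox{for all } i \geq 0.$$
The case $i=0$ is the hypothesis on $h$. To pass from $i$ to $i+1$, differentiate in $u$ and multiply by the inverse of the Jacobian matrix $\partial_u h_\sigma$. This inverse exists and converges because $h_0 = {\rm id}$. Substituting $h_\sigma(u)$ for $u$ in (\ref{e.adm}), we obtain
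$$\varphi(g_\tau(h_\sigma(u))) = F\big(\tau, h_\sigma(u), F_r(\sigma,u,j^{k+r}\varphi(u))\big),$$
as required.
\end{proof}

\subsection{}
Let $\sV$ be a finite set of holomorphic vector fields near $0 \in \C^n$. The {\em brackets} of $\sV$ are its elements and their iterated Lie brackets. We call $\sV$ {\em regular} if the values of the brackets at $u$ span a space whose dimension $d$ is constant for $u$ near $0$. These spaces then form an involutive subbundle. By Frobenius' theorem and a linear change of variables, there are coordinates $u = (t,z) \in \C^{n-d} \times \C^d$ and brackets $w_1, \ldots, w_d$ such that
$$v(t) = 0 \ \mbox{ for all } v \in \sV, \qquad w_i(0) = \partial/\partial z_i \ \mbox{ for } 1 \leq i \leq d.$$
For the rest of this section, we fix a regular $\sV$ and such coordinates.

Let $\sG$ be the group of one-parameter motions generated, under the product $(gh)_\tau = g_\tau \circ h_\tau$, by the flows $\exp(\tau^k v)$ with $v \in \sV$ and $k \geq 1$. Its elements preserve $t$, and $\sG$ is stable under replacing $\tau$ by a power of $\tau$.

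\begin{lemma}\label{l.finite}
There are $g^1, \ldots, g^d \in \sG$ such that the germ $e: (\C^n,0) \to (\C^n,0)$ given by
$$e(t,\tau_1, \ldots, \tau_d) = g^1_{\tau_1} \circ \cdots \circ g^d_{\tau_d}(t,0)$$
has an isolated zero at the origin.
\end{lemma}

\begin{proof}
An element $g \in \sG$ acts $\C[[\tau]]$-linearly on $\C[[\tau,u]]$ by $(g^*f)(\tau,u) = f(\tau, g_\tau(u))$. We first show that for each bracket $w$ there are $g \in \sG$ and $m \geq 1$ with
\begin{equation}\label{e.lead}
g^* = 1 + \tau^m w + O(\tau^{m+1}).
\end{equation}
For $w \in \sV$, take its flow. Suppose that $g^* = 1 + \tau^i V$ and $h^* = 1 + \tau^j W$, where $V = v + O(\tau)$ and $W = w + O(\tau)$. Then $g^*h^* - h^*g^* = \tau^{i+j}(VW - WV)$. Multiplying on the right by $(h^*g^*)^{-1} = 1 + O(\tau)$ gives
$$(h^{-1}g^{-1}hg)^* = g^*h^*(h^*g^*)^{-1} = 1 + \tau^{i+j}[v,w] + O(\tau^{i+j+1}).$$
So (\ref{e.lead}) follows by induction.

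Choose $g^i$ satisfying (\ref{e.lead}) for $w_i$. After replacing $\tau$ by suitable powers, we may assume that $m$ is the same for all $i$. Then $g^i_\tau(u) = u + \tau^m w_i(u) + O(\tau^{m+1})$. The $t$-component of $e(t,\tau)$ is $t$, and the $z$-component of $e(0,\tau)$ is
$$(\tau_1^m, \ldots, \tau_d^m) + O(|\tau|^{m+1}),$$
which is nonzero for small $\tau \neq 0$.
\end{proof}

\subsection{}
We call a formal series $f(t,z)$ {\em leafwise convergent} if
$$f(t,z) = \Theta(t,z,\lambda(t))$$
for some convergent $\Theta(t,z,s)$ and some finite list $\lambda(t)$ of formal series with $\lambda(0)=0$. For fixed $\lambda$, the series of this form are stable under substitution into convergent series. They are also stable under the vector fields in $\sV$, since these annihilate $t$. If $d=n$, leafwise convergence is ordinary convergence.

\begin{proposition}\label{p.leaf}
If the flow of every $v \in \sV$ is $\varphi$-admissible, then $\varphi$ is leafwise convergent.
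\end{proposition}

\begin{proof}
Take $g^1, \ldots, g^d$ and $e$ from Lemma \ref{l.finite}. By Lemma \ref{l.comp}, the motion $g^1_{\tau_1} \circ \cdots \circ g^d_{\tau_d}$ satisfies an identity (\ref{e.adm}). Setting $z=0$ in it gives
$$\varphi(e(t,\tau)) = F'(t,\tau,\lambda(t)), \qquad \lambda(t) := (j^r\varphi)(t,0) - (j^r\varphi)(0,0),$$
with $F'(t,\tau,s)$ convergent. Choose polynomials $\beta_1 = 1, \beta_2, \ldots, \beta_k$ in $(t,\tau)$ representing a basis of the local algebra of $e$. The map $(t,\tau,s) \mapsto (e(t,\tau),s)$ has the same local algebra, so Theorem \ref{t.W} (1) gives convergent $\Theta_i$ with
$$F'(t,\tau,s) = \sum_i \beta_i(t,\tau)\, \Theta_i(e(t,\tau), s).$$
Put $\theta_i(t,z) = \Theta_i(t,z,\lambda(t))$. Since $e$ preserves $t$, the substitution $s = \lambda(t)$ yields
$$\beta_1 \cdot (\varphi \circ e) = \sum_i \beta_i \cdot (\theta_i \circ e).$$
By Theorem \ref{t.W} (2), we conclude that $\varphi = \theta_1$.
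\end{proof}

\begin{proposition}\label{p.approx}
Let $\eta$ be a leafwise convergent solution of a system $Q(u, \eta, \partial_z \eta) = 0$, with $Q$ convergent. For every $\ell$, the system has a convergent solution $\eta' \equiv \eta$ modulo $(u)^{\ell+1}$.
\end{proposition}

\begin{proof}
Write $\eta = \Theta(t,z,\lambda(t))$ and expand
$$Q\big(t,z,\Theta(t,z,s), \partial_z\Theta(t,z,s)\big) = \sum_\alpha G_\alpha(t,s) z^\alpha.$$
For any $\lambda'(t)$ vanishing at $0$, the series $\Theta(t,z,\lambda'(t))$ solves the system if and only if $G_\alpha(t,\lambda'(t))=0$ for all $\alpha$. As $\C\{t,s\}$ is Noetherian, finitely many of these equations imply the rest. Apply Theorem \ref{t.Artin} to them and to their formal solution $\lambda$.
\end{proof}

\section{Proofs of Theorems \ref{t.main} -- \ref{t.conv}}

The argument applies to the following families, which need not be open in the Douady space.

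\begin{definition}\label{d.free}
A {\em free family} is a diagram $\sK \stackrel{\rho}{\leftarrow} \sU \stackrel{\mu}{\rightarrow} X$ of complex manifolds, with $\sK$ connected, in which $\rho$ is a proper surjective submersion with connected fibers and $\mu$ is a submersion that embeds each fiber of $\rho$.

For $u \in \sU$, let $L_u \subset T_u\sU$ be spanned by the values of the local sections of $T^\rho$ and $T^\mu$ and of their iterated brackets. Put
$$d = \max_{u \in \sU} \dim L_u, \quad \Sigma = \{u \in \sU : \dim L_u < d\}, \quad \sS = \{a \in \sK : \rho^{-1}(a) \subset \Sigma\}.$$
\end{definition}

\begin{lemma}\label{l.S}
The set $\sS$ is a nowhere-dense closed analytic subset of $\sK$.
\end{lemma}

\begin{proof}
By the Leibniz rule, $L_u$ is spanned by the brackets of the members of local frames of $T^\rho$ and $T^\mu$. So $\Sigma$ is locally defined by the vanishing of $d \times d$ minors, and is analytic. Take a product chart $(b,y)$ of $\sU$ with $\rho(b,y)=b$. Since the fibers of $\rho$ are connected, $b \in \sS$ if and only if $(b,y) \in \Sigma$ for all $y$ in the chart. Near each point of $\sK$, the set $\sS$ is thus an intersection of analytic sets, hence analytic. Finally, $\sS \neq \sK$ because $\Sigma \neq \sU$, and $\sK$ is connected.
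\end{proof}

We need the space of holomorphic maps from the fibers of $\rho$ to a manifold $Y$. It is the open subspace formed by the graphs in the relative Douady space of $\sU \times Y$ over $\sK$, and it may be singular or nonreduced.

\begin{theorem}[\cite{Dou, Po}]\label{t.Hom}
Let $\sU \to \sK$ be proper and flat, and let $Y$ be a complex manifold. There are a complex space $\sH$ over $\sK$ and a holomorphic map ${\rm ev}: \sU \times_\sK \sH \to Y$ with the following property. For every complex space $Z$ over $\sK$, the rule $h \mapsto {\rm ev} \circ ({\rm id} \times h)$ is a bijection from the $\sK$-morphisms $Z \to \sH$ to the holomorphic maps $\sU \times_\sK Z \to Y$.
\end{theorem}

Fix a free family, a point $a \in \sK$ and a complex manifold $Y$, and write $B = \rho^{-1}(a)$ and $A = \mu(B)$. Given $u_0 \in B$, we use coordinates $u = (b,y)$ on $\sU$ centered at $u_0$, where $b$ comes from coordinates on $\sK$ centered at $a$. For a formal map $\varphi: (B/\sU)_\infty \to Y$, we denote by $\varphi(u)$ its Taylor series at $u_0$ in a chart of $Y$.

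\begin{proposition}\label{p.jet}
For every formal map $\varphi: (B/\sU)_\infty \to Y$, there are a formal series $\eta(b)$ with $\eta(0)=0$ and convergent series $P(b,\zeta)$ and $E(u,\zeta)$ with the following properties.
\begin{itemize}
\item[(1)] $P(b,\eta(b))=0$ and $\varphi(u) = E(u,\eta(b))$.
\item[(2)] $\eta(b) = R(u, D\varphi(u))$, where $R$ is convergent and $D\varphi$ is a finite list of derivatives $\partial_y^\alpha \varphi_j$ of components of $\varphi$.
\item[(3)] Let $\eta'(b)$ be convergent, with $P(b,\eta'(b))=0$ and $\eta' \equiv \eta$ modulo $(b)^{\ell+1}$. Then the germ $E(u,\eta'(b))$ extends to a holomorphic map $\Phi$ from a connected neighborhood of $B$ to $Y$, and $\Phi = \varphi$ on $(B/\sU)_\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $o$ be the point of the fiber $\sH_a$ corresponding to $\varphi|_B$. Choose functions $\zeta_1, \ldots, \zeta_N$ on $\sH$, vanishing at $o$, which induce a basis of the Zariski cotangent space of $\sH_a$ at $o$. Then $(b,\zeta)$ embeds the germ $(\sH,o)$ in $\sK \times \C^N$, and $T_o\sH_a = \C^N$. Let $P(b,\zeta)$ be a list of generators of the ideal of the image. Near $(u_0,o)$, the map ${\rm ev}$ is the restriction of a convergent series $E(u,\zeta)$.

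We have $(B/\sU)_m = \sU \times_\sK (a/\sK)_m$ for all $m$. By Theorem \ref{t.Hom}, the map $\varphi$ therefore corresponds to a compatible sequence of $\sK$-morphisms $(a/\sK)_m \to \sH$, that is, to a formal section $\zeta = \eta(b)$. This gives (1).

A series $\eta'$ as in (3) is a holomorphic section of $\sH$ near $a$ that agrees with $\eta$ on $(a/\sK)_\ell$. So $\Phi = {\rm ev} \circ ({\rm id} \times \eta')$ satisfies (3).

For (2), apply Theorem \ref{t.Hom} with $Z$ the double point over $a$. It shows that a nonzero vector $\xi \in T_o\sH_a$ gives a nonzero first-order deformation of $\varphi|_B$, that is, a nonzero section of $(\varphi|_B)^*TY$. Near $u_0$ this section is $y \mapsto \partial_\zeta E(0,y,0)\,\xi$. As $B$ is connected, one of its Taylor coefficients is nonzero. Hence the linear forms $\partial_\zeta \partial_y^\alpha E_j(0,0,0)$ span the dual of $\C^N$. Select $N$ pairs $(\alpha,j)$ that give a basis, and let $D$ be the corresponding list of derivatives. The inverse function theorem, applied to $(u,\zeta) \mapsto (u, DE(u,\zeta))$, gives a convergent $R$ with
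$$\zeta = R(u, DE(u,\zeta)).$$
Since $\eta$ does not depend on $y$, (1) implies $D\varphi(u) = (DE)(u,\eta(b))$. Substituting $\zeta = \eta(b)$ proves (2).
\end{proof}

\begin{lemma}\label{l.descent}
Let $\psi: (A/X)_\infty \to Y$ be a formal map. Let $\Phi$ be a holomorphic map from a neighborhood of $B$ to $Y$ such that ${\rm d}\Phi|_{T^\mu}=0$ and $\Phi = \psi \circ \mu$ on $(B/\sU)_\ell$. Then $\Phi = \Psi \circ \mu$ near $B$ for a unique holomorphic germ $\Psi: (A/X)_\sO \to Y$, and $\Psi = \psi$ on $(A/X)_\ell$.
\end{lemma}

\begin{proof}
Near $p \in B$, write $\mu$ as a projection $X \times \C^k \to X$. Then $\Phi$ is independent of the second factor, so $\Phi = \Psi_p \circ \mu$ for a unique germ $\Psi_p$ at $\mu(p)$. Since $\mu|_B: B \to A$ is an isomorphism, these germs form a section over $A$ of the sheaf of holomorphic maps from $X$ to $Y$. A section over a compact set extends to a neighborhood, which gives $\Psi$.

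In the same local description, $B$ is the graph of a map from an open subset of $A$ to $\C^k$. Extending this map locally to $X$ gives a local section $\sigma$ of $\mu$ that sends $A$ into $B$, and hence $(A/X)_\ell$ into $(B/\sU)_\ell$. Therefore $\Psi = \Phi \circ \sigma = \psi \circ \mu \circ \sigma = \psi$ on $(A/X)_\ell$ near $\mu(p)$.
\end{proof}

All three theorems of the introduction follow from the next one, in which the formal map need not be invertible.

\begin{theorem}\label{t.maps}
In a free family, let $a \in \sK \setminus \sS$ and $A = \mu(\rho^{-1}(a))$. Let $\psi: (A/X)_\infty \to Y$ be a formal map to a complex manifold. Then for every $\ell$ there is a holomorphic germ $\Psi: (A/X)_\sO \to Y$ that agrees with $\psi$ on $(A/X)_\ell$. If $d = \dim \sU$, then $\psi$ itself converges.
\end{theorem}

\begin{proof}
Choose $u_0 \in B \setminus \Sigma$ and apply Proposition \ref{p.jet} to $\varphi = \psi \circ \mu$. Let $\sV$ consist of the fields $\partial/\partial y_i$, which form a frame of $T^\rho$, and of a frame $v_1, \ldots, v_k$ of $T^\mu$ near $u_0$. Since $u_0 \notin \Sigma$, the set $\sV$ is regular. Take coordinates $(t,z)$ for it as in Section 2.

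We check that the flow $g_\tau$ of each element of $\sV$ is $\varphi$-admissible. The flow of $v_j$ preserves $\mu$, so $\varphi(g_\tau(u)) = \varphi(u)$. The flow of $\partial/\partial y_i$ preserves $b$, so Proposition \ref{p.jet} (1) and (2) give
$$\varphi(g_\tau(u)) = E(g_\tau(u), \eta(b)) = E\big(g_\tau(u), R(u, D\varphi(u))\big).$$
By the chain rule, admissibility does not depend on the coordinates. Proposition \ref{p.leaf} now shows that $\varphi$ is leafwise convergent. As $D$ is built from elements of $\sV$, the series $\eta = R(u, D\varphi)$ is leafwise convergent too.

Regarded as a series in $u$, $f = \eta$ solves the system
\begin{equation}\label{e.system}
\frac{\partial f}{\partial y_i} = 0, \qquad P(b,f) = 0, \qquad v_j\big(E(u,f(u))\big) = 0 \qquad \mbox{for all } i, j.
\end{equation}
The elements of $\sV$ annihilate $t$, so in the coordinates $(t,z)$ this system has the form $Q(u,f,\partial_z f)=0$. By Proposition \ref{p.approx}, it has a convergent solution $\eta' \equiv \eta$ modulo $(u)^{\ell+1}$.

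The first two groups of equations say that $\eta'$ depends only on $b$ and satisfies the hypothesis of Proposition \ref{p.jet} (3). We obtain a holomorphic map $\Phi$ on a connected neighborhood of $B$ which equals $\psi \circ \mu$ on $(B/\sU)_\ell$. The last group says that ${\rm d}\Phi|_{T^\mu}$, a holomorphic section of ${\rm Hom}(T^\mu, \Phi^*TY)$, vanishes near $u_0$. By the identity theorem it vanishes everywhere, and Lemma \ref{l.descent} gives $\Psi$.

If $d = \dim \sU$, then $\eta$ converges. We can then take $\eta' = \eta$, and the resulting $\Psi$ works for all $\ell$ at once.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.conv}]
By (i)--(iii), the universal family is a free family. We prove both theorems for an arbitrary free family, with $\sS$ as in Definition \ref{d.free}. By Lemma \ref{l.S}, this set is analytic and nowhere dense. Theorem \ref{t.conv} is the last assertion of Theorem \ref{t.maps}.

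Let $A$ be a member of $\sK \setminus \sS$, let $\psi: (A/X)_\infty \to (\tilde A/\tilde X)_\infty$ be a formal isomorphism, and let $\ell \geq 1$. Theorem \ref{t.maps} with $Y = \tilde X$ gives a holomorphic $\Psi$ that agrees with $\psi$ on $(A/X)_\ell$. Thus $\Psi$ maps $A$ isomorphically onto $\tilde A$, and ${\rm d}\Psi$ is invertible along $A$ because $\ell \geq 1$. A local biholomorphism that is injective on a compact set is injective on a neighborhood of it. Hence $\Psi$ is a biholomorphism $(A/X)_\sO \to (\tilde A/\tilde X)_\sO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.bundle}]
We use the translation argument of \cite{Hw19}. We may assume that the base $A$ of $W$ is connected. Put $\sK = H^0(A,W)$ and $\sU = \sK \times A$, and define $\mu: \sU \to W$ by $\mu(s,x) = s(x)$. Global generation makes $\mu$ a submersion, so this is a free family. By the preceding proof, $s(A) \subset W$ satisfies the formal principle for some section $s$. Fiberwise translation by $-s$ is an automorphism of the total space that carries $s(A)$ to the zero section.
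\end{proof}

\begin{remark}\label{r.curves}
Let $\sK$ be a connected open set of smooth rational curves with globally generated normal bundles in the Douady space of $X$. Conditions (i)--(iii) then hold. The positive parts $N^+_{A/X}$ of the normal bundles define a distribution on $\sK$ with fibers $H^0(A,N^+_{A/X})$. Conjecture 1.10 of \cite{Hw24} predicts that formal isomorphisms converge for general members if this distribution is bracket-generating.

To deduce this from Theorem \ref{t.conv}, suppose that $d < \dim \sU$, and consider the coordinate $t_1$ at a point $u_0 \notin \Sigma$. It is annihilated by $T^\rho$, so it equals $f \circ \rho$ for a nonconstant function $f$ on a connected open set $\sK_0 \subset \sK$. The form ${\rm d}(f \circ \rho)$ vanishes on $T^\mu$ near $u_0$, hence on all of $\rho^{-1}(\sK_0)$. At the point $x$ of a member $A$, we have ${\rm d}\rho(T^\mu) = H^0(A, N_{A/X} \otimes {\bf m}_x)$, and these spaces span $H^0(A,N^+_{A/X})$ as $x$ varies. So $f$ is a nonconstant first integral of the distribution, which therefore cannot be bracket-generating.
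\end{remark}

Our argument does not settle Conjecture \ref{c.Hi} for members of $\sS$. For them the orbits of $T^\rho$ and $T^\mu$ drop in dimension along the whole fiber $B$, and the derivatives transverse to the orbit through $u_0$ can no longer be removed from (\ref{e.system}) by a choice of coordinates.

\end{document}
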